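\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Alt}{{\rm Alt}}
\newcommand{\Tr}{\mathop{\rm Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\op}{{\rm op}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{The diameter of the symmetric group\\ is $n^{O(\log\log\log n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Given arbitrary generators of $\Sym(n)$ or $\Alt(n)$, we ask how long
a word must be allowed to be in order to reach every element. Babai's
conjecture predicts a polynomial bound, while the best published bound,
due to Helfgott and Seress, is $\exp(O(\log^4n\log\log n))$.

We prove the bound $n^{O(\log\log\log n)}$. We also prove two polynomial
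bounds. Words of polynomial length map any $k$-tuple of distinct points
to any other, for $k$ as large as $n^{1/\log\log n}$. They reach the
whole group if there are at least $\exp(n^\alpha)$ generators, for a fixed
$\alpha>0$. The conjecture itself remains open.
\end{abstract}

\section{Introduction}
\subsection{Background}
Let $\Omega$ be a set of $n$ points, and let $S$ generate
$G=\Alt(\Omega)$ or $\Sym(\Omega)$. Write $B(\ell)$ for the set of
products of at most $\ell$ elements of $S\cup S^{-1}$. The {\em diameter}
is the least $\ell$ with $B(\ell)=G$.

Permutation group algorithms depend on transversals whose elements are
short words. The deep sifting of Beals~\cite{Beals} keeps these words
short while the base is short. By a theorem of Kelsey and
Roney-Dougal~\cite{KRD}, this suffices to find blocks of imprimitivity
quickly unless all primitive actions of the group are built from
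alternating groups. For the alternating groups themselves every base is
long, and it is not known whether short words in the given generators
even exist. That the diameter is $n^{O(1)}$ is the alternating case of
Babai's conjecture~\cite{BS92}.

Babai and Seress~\cite{BS88} obtained $\exp((1+o(1))\sqrt{n\log n})$.
Helfgott and Seress~\cite{HS} obtained $\exp(O(\log^4n\log\log n))$,
which has remained the record; see~\cite{EMST,LT}. Polynomial bounds are
known if some generator fixes many points, by work of Babai, Beals and
Seress~\cite{BBS} and of Bamberg et al.~\cite{BGHHSS}. Our main result is:

\begin{theorem}\label{main}
For every generating set of $\Alt(n)$ or $\Sym(n)$, the diameter is at
most $n^{O(\log\log\log n)}$.
\end{theorem}

The exponent is unbounded, so this falls short of the conjecture.
Section~\ref{conclusion} says where the loss occurs.

\subsection{Transversals and short words}
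The usual connectivity argument gives words of length $n^{O(k)}$ forming
a transversal for the stabilizer of $k$ points. We remove the dependence
on $k$ over a long range.

\begin{theorem}\label{tuples}
There is a constant $C_0$ such that, for $n\geq100$, every $S$, and
$k=\lfloor n^{1/\log\log n}\rfloor$, some random element of $B(n^{C_0})$
maps any $k$-tuple of distinct points to any other with probability
$(1\pm n^{-k})/(n(n-1)\cdots(n-k+1))$.
\end{theorem}

Once there are many short words, a second argument takes over.

\begin{theorem}\label{large}
If $0<\alpha\leq1$ and $|B(\ell)|\geq\exp(n^\alpha)$, then the diameter is
at most $\ell\, n^{O(\log(2/\alpha))}$.
\end{theorem}

\subsection{Growth arguments}
We alternate between two tasks: making a highly transitive set of words
from a large one, and making a larger set from a highly transitive one.
This plan is due to Helfgott and Seress~\cite{HS}, who build on
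Babai~\cite{Babai} and Pyber~\cite{Pyber}. We also use their device of
conjugating a pointwise stabilizer by a setwise stabilizer.

Several other ideas are borrowed. Section~\ref{start} adapts the entropy
argument of Ozawa~\cite{Ozawa} and Erschler and Ozawa~\cite{EO}, a
determinant comparison in the style of Kleiner~\cite{Kleiner} and Shalom
and Tao~\cite{ST}, and Jordan's shrinking of commutators. The counting in
Section~\ref{markers} is in the spirit of Brauer and Fowler~\cite{BF}.
Lemma~\ref{profile} is modelled on the threshold argument for symmetric
codes in~\cite{KKMPSU}, and Lemma~\ref{pair} on Broder and
Shamir~\cite{BrS}. Our argument uses the classification of finite simple
groups only through a theorem of Mar\'oti~\cite{Maroti}.

\subsection{Organization}
Section~\ref{uniform} defines uniform words and gives a smoothing lemma.
Section~\ref{start} produces a first supply of elements.
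Section~\ref{raise} turns elements into uniform words.
Section~\ref{markers} goes in the other direction and proves
Theorem~\ref{tuples}. Section~\ref{beyond} proves Theorems~\ref{main}
and~\ref{large}.

\section{Uniform words}\label{uniform}
\subsection{Conventions}
Logarithms are natural, $L=\log n$, and $n$ is large. The letters $c,C$
denote positive absolute constants, which may change from line to line.
The set $\Omega^{(k)}$ of $k$-tuples of distinct points has size $(n)_k$.
Permutations act on functions by $(gF)(\alpha)=F(\alpha^g)$. Unmarked
norms are Euclidean, also for matrices. We write $A_{(Y)}$ for the set of
elements of $A$ fixing $Y$ pointwise. For a tuple $Y$ we have
\begin{equation}\label{orbit}
|B(\ell)_{(Y)}|\cdot|Y^{B(\ell')}|\leq|B(\ell+\ell')|.
\end{equation}

Call $B(\ell)$ {\em wide} if all its nonidentity elements move more than
$0.63n$ points. Applying the main theorem of~\cite{BGHHSS} to the
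generating set $B(\ell)$ gives:

\begin{proposition}[\cite{BGHHSS}]\label{small}
If $B(\ell)$ is not wide, then the diameter is at most $\ell n^C$.
\end{proposition}

The {\em level} of the irreducible $\Sym(n)$-module indexed by a partition
$\lambda$ is $n-\lambda_1$. The level of any module is the greatest level
of a constituent, and it is subadditive under tensor products. For
$d\leq m\leq n/2$, each irreducible of level $d$ occurs at least
$\binom md$ times in the functions on $\Omega^{(m)}$. These constituents
span a space of dimension at most $\binom md n^d$. When $d=m$, this space
consists of the functions whose sum over any one coordinate is zero.

\begin{definition}
A {\em $t$-uniform word of length $\ell$} is a random element $\sigma$ of
$B(\ell)$ with $\|\E\sigma\|_\op\leq n^{-100t}$ on all irreducibles of
levels $1,\ldots,t$.
\end{definition}

Its transition probabilities on $\Omega^{(t)}$ are within $n^{-100t}$ of
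uniform, so $B(\ell)$ is then $t$-transitive. If a random element has norm
at most $e^{-\epsilon}$ on these levels, then a product of
$\lceil100tL/\epsilon\rceil$ independent copies is $t$-uniform. We call
this {\em amplification}.

\subsection{Smoothing}
Let $k\leq m\leq n/2$. Let $F$ be a function on $m$-subsets of $\Omega$,
with values in an orthogonal module of level at most $e\leq t$. For a
$k$-set $W$ put $F_\sigma(W)=\E\,\sigma F(Z)$, where $Z$ is a random
$m$-set containing $W^\sigma$. Define $F_*(W)$ in the same way with
$\sigma$ uniform in $\Sym(\Omega)$.

\begin{lemma}\label{smooth}
If $\sigma$ is $t$-uniform, then in mean square norms
$$\|F_\sigma-F_*\|\leq\big(2(k/m)^{(t-e)/2}+n^{-100t}\big)\|F\|.$$
\end{lemma}
\begin{proof}
Decompose $F$ by its level $d$ as a function of $Z$. Averaging over the
$m$-sets containing a $k$-set multiplies the squared norm of the level $d$
part by $(k)_d(n-m)_d/((m)_d(n-k)_d)\leq(k/m)^d$. (These are the classical
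eigenvalues for inclusion matrices.) The parts with $d\leq t-e$ lie in a
module of level at most $t$, where the two averages over $\sigma$ agree up
to $n^{-100t}$. On the other parts both averages are contractions.
\end{proof}

We mostly use the following case. For each $Z$ let $z_Z$ be a random
permutation fixing $Z$ pointwise, and let $F(Z)$ be its transition matrix
on $\Omega^{(b)}$. Then $e=2b$ and $\|F(Z)\|^2\leq n^b$. Also
$F_\sigma(W)$ is the transition matrix of $\sigma z_Z\sigma^{-1}$, which
fixes $W$. Finally $F_*(W)$ is that of a uniformly random conjugate of
$z_Z$ lying in $\Sym(\Omega\setminus W)$, with $Z$ uniform.

\section{A first supply of elements}\label{start}
Fix $k\leq n/2$. For a symmetric generating set $S$ of $\Alt(n)$, let
$\mu$ give mass $1/2$ to the identity and spread the rest uniformly over
$S$. Let $\gamma(S)$ be the least eigenvalue of $1-\E_{s\sim\mu}s$ on the
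functions on $\Omega^{(k)}$ with sum zero. Call $S$ {\em extremal} if it
minimizes $\gamma(S)$ subject to $|S|\leq n^3$.

\begin{proposition}\label{first}
If $S$ is extremal, then $\gamma(S)\geq n^{-C}$ or
$\log|B(n^C)|\geq L^{1.7}$.
\end{proposition}
\begin{proof}
Certainly $\log|B(n)|\geq L$. So it is enough to prove the following for
$(a,\beta,a')=(1,0.48,1.45)$ and $(1.45,0.72,1.7)$: if
$\log|B(n^{C_1})|\geq L^a$ for an integer $C_1\geq1$, then for some $C_2$ either
$\gamma=\gamma(S)\geq n^{-C_2}$ or $\log|B(n^{C_2})|\geq L^{a'}$.
Suppose both fail. Put $\ell=n^{C_1+3}$, $\delta=\ell^{-100}$ and
$\kappa=L^\beta$. All times $t$ below are integers between $\delta^{-10}$
and $n^{C_2}/2$.

{\em Covariances.} Let $f$ be an eigenvector for $\gamma$. Put
$b(s)=sf-(1-\gamma)f$ and $Q=\E\,b(s)b(s)^T$, and scale $f$ so that
$\Tr Q=1$. Then $1/(2\gamma)\leq\|f\|^2\leq1/\gamma$. Define
$$TX=\E\,sXs^T,\qquad X_t=t^{-1}\sum_{i\geq0}(1-1/t)^iT^iQ.$$
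Exposing one letter at a time shows that $gf$ has covariance at most
$CtX_t$ for $g\sim\mu^{*t}$ or $\mu^{*(t+1)}$.

Let $r_t(\theta)=\Tr X_t(X_t+\theta)^{-1}$. Take $\theta>0$ with
$r_t(\theta)\leq\kappa$, and put $A=X_t+\theta$. The eigenvalues $m_j(g)$
of $A^{-1}gAg^T$ have product $1$, and $T^iX_t\leq(1-1/t)^{-i}X_t$. Hence
\begin{equation}\label{distort}
\E_{g\sim\mu^{*i}}\sum_j\big(m_j(g)-1-\log m_j(g)\big)
\leq\big((1-1/t)^{-i}-1\big)\kappa.
\end{equation}
All summands are nonnegative. Taking $i=1$ gives
$m_j(s)=1+O(n^2t^{-1/2})$ for $s\in S$.

Let $I_s$ be the relative entropy of $s\mu^{*t}$ with respect to
$\mu^{*(t+1)}$. Its mean is $H(\mu^{*(t+1)})-H(\mu^{*t})\leq L^2/t$, so
each $I_s\leq1/2$. Put $D_t=1+t\,\E I_s$. If two laws have relative
entropy $I\leq1/2$, then Cauchy--Schwarz with the Hellinger distance
bounds the squared difference of the means of a function by $4I$ times the
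sum of its variances. The means of $\langle\xi,gf\rangle$ under our two
laws differ by $(1-\gamma)^t\langle\xi,b(s)\rangle$, and the variances are
at most $Ct\,\xi^TA\xi$. Therefore $b(s)^TA^{-1}b(s)\leq CtI_s$, and
\begin{equation}\label{fisher}
\Tr(QA^{-1})\leq CD_t.
\end{equation}

Let $\lambda=\lceil\kappa\rceil$. We have
$\Tr(gQg^TA^{-1})\leq\max_jm_j(g)\Tr(QA^{-1})$, and
$m\leq2+2(m-1-\log m)$ for all $m>0$. Averaged over $i$ with the weights defining
$X_{t/\lambda}$, the right side of (\ref{distort}) is at most $2$. Thus
\begin{equation}\label{descend}
\Tr(X_{t/\lambda}A^{-1})\leq CD_t.
\end{equation}

{\em A subspace of small dimension.} Consider
$t=\delta^{-10}\lambda^i$ for $0\leq i\leq N=\lceil C_3L/\log L\rceil$.
Here $C_3$ is large in terms of $C_1$, and $C_2$ is large in terms of
$C_3$. We claim that $r_t(\delta)\leq\kappa$ for one of these $t$.

Suppose not. The function $\log\det(1+X_t/\theta)+\kappa\log\theta$ has
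derivative $\kappa-r_t(\theta)$ with respect to $\log\theta$. Its minimum
$\Psi(t)$ is thus attained at some $\theta>\delta$ with
$r_t(\theta)=\kappa$, and $\kappa\log\delta\leq\Psi(t)\leq1$. Put
$\rho=CD_t/\kappa$, with $C$ from (\ref{descend}). As $\log\det M\leq\Tr(M-1)$,
$$\log\frac{\det(1+X_{t/\lambda}/(\rho\theta))}{\det(1+X_t/\theta)}
\leq\Tr(X_{t/\lambda}A^{-1})/\rho-\kappa\leq0.$$
So $\Psi(t/\lambda)\leq\Psi(t)+\kappa\log(CD_t/\kappa)$. Entropy is
concave in time, so the $D_t$ sum to $O(N+L^{a'})$. The geometric mean of
$CD_t/\kappa$ is therefore at most $L^{-0.01}$. This gives
$\Psi(\delta^{-10})\leq1-0.01\,C_3\kappa L<\kappa\log\delta$, proving the
claim.

For this $t$, at most $2\kappa$ eigenvalues of $X_t$ exceed $\delta$.
Choose a spectral gap of length at least $\delta/(2\kappa+1)$ within
$[\delta,2\delta]$, and let $P$ be the spectral projection above it. Since
$\|sX_ts^T-X_t\|_\op\leq\delta^4$, the usual perturbation bound for
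spectral projections gives $\|sP-Ps\|_\op\leq\delta^2$. Put $d(g)=gf-f$.
By (\ref{fisher}) with $\theta=\delta$, we have
$\|(1-P)d(s)\|\leq n^2\sqrt\delta$. Using $d(gh)=d(g)+gd(h)$ we get, for
all $g\in B(\ell)$,
$$\|gP-Pg\|_\op\leq\delta^{1.9},\quad\|d(g)\|\leq\ell^2,\quad
\|(1-P)d(g)\|\leq\delta^{0.45}.$$

{\em Commutators.} Put $\tau(g)=\|(g-1)P\|_\op$. The matrices $PgP$ lie in
the unit ball of a space of dimension at most $4\kappa^2=o(L^a)$. By
pigeonhole, some $z\neq1$ in $B(2n^{C_1})$ has $\tau(z)\leq1/50$.

The conjugates of any $z\neq1$ by $B(n^2)$ generate $\Alt(n)$, because
subgroup chains have length below $n^2$. So one of them, $y$, does not
commute with $z$. From
$$zy-yz=(z-1)(y-1)-(y-1)(z-1)$$
we get $\tau([z,y])\leq2\tau(z)^2+O(\delta^{1.9})$. After
$\log_2\log(1/\delta)+O(1)$ repetitions we have $z\neq1$ with
$\tau(z)\leq\delta$. One more commutator gives $w\neq1$ with
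$\tau(w)\leq\delta$ and
$$\|d(w)\|=\|(z-1)d(y)-(y-1)d(z)\|\leq\delta^{0.4}.$$
All words used lie in $B(\ell)$. For $g\in B(n^2)$,
$$\|d(w^g)\|=\|(w-1)(f+d(g))\|\leq\delta^{0.3}.$$
At most $n^2$ of these conjugates generate $\Alt(n)$. With their inverses
they form a set $S'$ with
$\gamma(S')\leq\delta^{0.6}/\|f\|^2<\gamma$, contrary to extremality.
\end{proof}

\section{From many elements to uniform words}\label{raise}
We give two ways to raise the level of a uniform word. The first is for
levels up to about $L$, and the second for all higher levels.

\subsection{Frames and kernels}
Let $\Omega'$ have $n'=(1-o(1))n$ points. A {\em frame} is a real matrix
$\Phi$ with rows indexed by $\Omega'$ and column sums zero. Its
{\em purity} is $\|\Phi\Phi^T\|^2$. A {\em kernel} is a frame $K$ whose
columns are indexed by triples $(u,v,w)$ from $\Omega'$, and vanish unless
$u,v,w$ are distinct. Put
$$K[\Phi_1,\Phi_2,\Phi_3]=n^{3/2}K(\Phi_1\otimes\Phi_2\otimes\Phi_3).$$
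A {\em slice} of $K$ is a submatrix in which one of $u,v,w$ is fixed. Call
$K$ {\em flat} if its columns have norm at most $8n^{-3/2}$, its slices
have operator norm at most $n^{-2/3}$, and $\|K\|_\op\leq2n^{-1/2}$. Let
$J$ project each of the three column indices onto the vectors of sum zero.

\begin{lemma}\label{moments}
Let $\pi$ be uniform in $\Sym(\Omega')$.
\begin{enumerate}
\item For any kernel and frames,
$\E\|(\pi K)[\Phi_1,\Phi_2,\Phi_3]\|^2\leq C\|K\|^2\prod_i\|\Phi_i\|^2$.
\item Let $K$ be flat, let $\Phi$ have norm $1$ and purity $\eta$, and put
$\Phi'=(\pi K)[\Phi,\Phi,\Phi]$. Then
$\E\|\Phi'\|^2=\|KJ\|^2+O(\eta)+o(1)$ and $\E\|\Phi'\|^4\leq C$. The mean
purity of $\Phi'$ is at most $C(\eta^{3/2}+\eta n^{-1/3}+n^{-1})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a tensor $a$ and a partition $p$ of its indices, let $a[p]$ be the sum
of the entries whose indices are constant on each part of $p$. Order
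partitions by refinement, with M\"obius function $\mathfrak m$. M\"obius
inversion gives $\E\langle\pi a,b\rangle=\sum_{p,q}W(p,q)a[p]b[q]$, where
$$W(p,q)=\sum_{\tau\leq p,\ \tau\leq q}
\mathfrak m(\tau,p)\mathfrak m(\tau,q)/(n')_{|\tau|}.$$
Thus $W(p,q)=(1+o(1))\mathfrak m(p,q)n^{-|p|}$ if $p\leq q$, and
$W(p,q)=O(n^{-|p|-1})$ otherwise.

Here $b$ is a tensor product of three or six matrices $D=\Phi\Phi^T$. View
each as an edge of a graph on the parts of $q$. A vertex of degree one
makes $b[q]=0$, and an isolated loop contributes $\Tr D$. Let $e(q)$ count
the other edges. When $b[q]\neq0$, each of their indices occurs in at
least two factors. Cauchy--Schwarz then bounds their contribution by the
product of the $\|D\|$. So $|b[q]|\leq\prod\Tr D$ always, and
$|b[q]|\leq\eta^{e(q)/2}$ in part~2.

For second moments, $a=n^3K^TK$. Then $a[p]=0$ unless $p$ is a partial
matching between the two triples, in which case
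$|a[p]|\leq n^{|p|}\|K\|^2$. This proves part~1. In part~2, the terms with
$e(q)=0$ and $p\leq q$ sum to $\|KJ\|^2+o(1)$, and the rest are
$O(\eta+1/n)$.

For the fourth moment and the purity, $a$ has twelve indices, and its
entries are $O(1)$ by the bound on columns. So each term is
$O(\eta^{e(q)/2})$, and is $O(1/n)$ unless $p\leq q$. It remains to
bound the purity terms with $p\leq q$ and $e=e(q)\in\{0,2\}$. Up to a
constant, such a term is at most $(\eta^{1/2}n)^e$ times an average of
$|\Tr(M_1M_2)|$. Each $M_i$ has the form
$K(E_1\otimes E_2\otimes E_3)K^T$. Of the six matrices $E_j$, exactly $e$
are matrix units, and the others are orthogonal projections. We bound one
$M_i$ in operator norm and the other in trace norm. For $e=0$ this gives
$O(n^{-1})$. For two matrix units in the same $M_i$ it gives
$O(n^{-1}\cdot n^{-2})$. For one in each it gives
$O(n^{-4/3}\cdot n^{-1})$. The result follows.
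\end{proof}

\subsection{Low levels}
\begin{lemma}\label{low}
Let $t\geq100$, $\Delta\geq1$ and $t+\Delta\leq L^2$. Suppose that
$B(2\ell)$ is wide, that there is a $t$-uniform word $\sigma$ of length
$\ell$, and that $|B(\ell)|\geq n^{t+C\Delta\log L}$. Then there is a
$(t+\Delta)$-uniform word of length $\ell\,C^\Delta L^C$.
\end{lemma}
\begin{proof}
Let $g$ be either $\sigma$ or a uniform element of $B(\ell)$, each with
probability $1/2$. The {\em energy} of a vector $F$ is $\E\|gF-F\|^2$. Let
$\gamma_i$ be the least energy of a unit vector in an irreducible of
level $i$. Then $\gamma_i\geq1/2$ for $1\leq i\leq t$. Take large
constants $\Lambda$ and $C'$. It suffices to prove
$\gamma_i\geq L^{-C'}\Lambda^{t-i}$ for $t<i\leq t+\Delta$, since we can
then amplify a lazy symmetric version of $g$.

Let $i$ be the first failure. Then $\gamma_{i'}\geq\Lambda\gamma_i$ for
$1\leq i'<i$. So a vector of level below $i$ and energy at most $2\gamma_i$ is
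within $\epsilon=O(\Lambda^{-1/2})$ of its average over $\Sym(\Omega)$.

{\em A flat kernel.} Take a function of level $i$ on $\Omega^{(i)}$
realizing $\gamma_i$. Write its argument as $(Y,x,u,v,w)$, and view it as a
family of kernels $T_Y$ on $\Omega\setminus Y$ with row index $x$. Then
$T_YJ=T_Y$. Norms of families are root mean squares over the parameter,
and we scale so that $\|T\|=1$.

Form the column norms of $T_Y$, the matrices $(MM^T)^{1/2}$ for its slices
$M$, and $(T_YT_Y^T)^{1/2}$. These operations are equivariant and
$\sqrt2$-Lipschitz~\cite{AY}, and their results have level below $i$. Their
averages are, respectively, a constant at most $2n^{-3/2}$, and
multiples of projections with norms at most $2/n$ and $2n^{-1/2}$.

We deduce that $T$ is within $O(\epsilon)+o(1)$ of a family of flat
kernels. First delete the columns of norm above $4n^{-3/2}$. This moves
$T$ by $O(\epsilon)$; call the resulting columns $\xi_{uvw}$. Let $\Pi_u$
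project onto the left singular vectors of the new $u$-slice with singular
value above $n^{-3/4}$, and define $\Pi'_v,\Pi''_w$ similarly. Each has
rank at most $16n^{1/2}$. Let $\Pi_0$ be the spectral projection of
$n^{-1}\sum_u(\Pi_u+\Pi'_u+\Pi''_u)$ above $n^{-0.4}$, of rank at most
$48n^{0.9}$. Replace each column by
$$(1-\Pi_0)(1-\Pi_u-\Pi'_v-\Pi''_w)\xi_{uvw}.$$
By the preceding paragraph this moves the family by $O(\epsilon)+o(1)$.
In a $u$-slice, the part with $1-\Pi_u$ has operator norm at most
$n^{-3/4}$. The part with $\Pi'_v$ has Gram matrix at most
$$16n^{-2}\sum_v(1-\Pi_0)\Pi'_v(1-\Pi_0)\leq16n^{-1.4},$$
and likewise for $\Pi''_w$. So all slices satisfy the required bound.
Finally truncate the singular values of the whole matrix at $2n^{-1/2}$.
This is left multiplication by a contraction, so it preserves the other
bounds. It moves the family by $O(\epsilon)+o(1)$.

Now let $K_Y$ be the nearest flat kernel to $T_Y$ on $\Omega\setminus Y$.
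Projection onto a closed convex set is $1$-Lipschitz. Hence $K$ has energy
at most $\gamma_i$, and $\|KJ\|^2\geq0.8$ if $\Lambda$ is large.

{\em Twisting.} Let $Y_0$ be a random tuple of $t-16$ points, and put
$\Omega'=\Omega\setminus Y_0$. We consider families $\Phi(Z,\omega)$ of
frames on $\Omega'$. Here $Z$ consists of $Y_0$ and some independent
random tuples from $\Omega'$, while $\omega$ is auxiliary randomness.
A permutation acts on $Z$ and on the rows, but not on $\omega$. We regard
$K$ as such a family, using one tuple of at most $\Delta+12$ points to
complete $Y_0$ to $Y$.

To {\em twist} a family $\Phi$ is to replace it by $\sigma\Phi$, adding a
fresh copy of $\sigma$ to $\omega$. By the triangle inequality this
multiplies the energy by at most $C$. For fixed $Y_0$, the image under
$\sigma$ of $Y_0$ and any $16$ other points is essentially uniform. So in
moments involving at most $16$ points, a twisted family behaves like the
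original at uniform parameters, carried to $\Omega'$ by a uniform
bijection. The error is at most $n^{-50t}$, which is negligible
below. The same is true after applying a fixed permutation to the
twisted family.

{\em Iteration.} Start with a large constant number of random points of
$\Omega'$. Their indicator vectors, centered and scaled, form a frame of
norm $1$, energy zero, and purity at most a small constant $\eta_0$. Given
$\Phi_a$, twist it to obtain $\Phi$. Take a twisted copy of $K$ with fresh
parameters apart from $Y_0$, and set
$$\Phi'=K[\Phi,\Phi,\Phi],\qquad\Phi_{a+1}=\Phi'/\max(\|\Phi'\|,1/2).$$
Thus all the frames $\Phi_a$ have norm at most $1$. We have
$$g\Phi'-\Phi'=(gK-K)[\Phi,\Phi,\Phi]
+\big((gK)[g\Phi,g\Phi,g\Phi]-(gK)[\Phi,\Phi,\Phi]\big).$$
Apply Lemma~\ref{moments}(1) to the first term using the twist of $\Phi$,
and to the telescoped second term using the twist of $K$. It follows that the
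energy of $\Phi_{a+1}$ is at most $C$ times the sum of $\gamma_i$ and the
energy of $\Phi_a$.

Call $\Phi_a$ {\em good} if it has norm $1$ and purity at most $\eta_a$,
where $\eta_{a+1}=C(\eta_a^{3/2}+\eta_an^{-1/3}+n^{-1})$. Given that
$\Phi$ is good, Lemma~\ref{moments}(2) and the inequalities of
Paley--Zygmund and Markov make $\Phi_{a+1}$ good with probability at least
$c$. After $O(\log L)$ rounds we have $\eta_a\leq C/n$. The energy is then
at most $L^C\gamma_i$, and the frame is good with probability at least
$L^{-C}$.

Place side by side a large constant number $r$ of twisted copies of this
family, independent given $Y_0$, and divide by $\sqrt r$. Call the result
$\Phi$. Let $\Pi$ project onto the vectors of sum zero on $\Omega'$.
Conditioned on being good, each copy has mean Gram matrix $\Pi/(n'-1)$.
So with probability at least $L^{-C}$,
\begin{equation}\label{gram}
\|\Phi\Phi^T-\Pi/(n'-1)\|\leq n^{-1/2}/100.
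\end{equation}
If $C'$ is large, we can fix $Z$ and $\omega$ satisfying (\ref{gram}) so
that $\|(a\Phi-\Phi)(Z,\omega)\|\leq1/100$ for half of all $a\in B(\ell)$.
The tuple $Z$ has $t+O(\Delta\log L)$ points, so two such elements
$a\neq a'$ agree on $Z$. Permuting the rows of $\Phi$ by $z=a'a^{-1}$ then
moves $\Phi$ by at most $1/50$. But $z$ moves more than $0.63n$ points, so
(\ref{gram}) gives $\Tr((2-z-z^T)\Phi\Phi^T)\geq1.26-0.04$. This is a
contradiction.
\end{proof}

\subsection{High levels}
We need Roichman's bound~\cite{Roichman}. There are constants $q<1$ and
$c>0$ such that, for large $n$ and $z\in\Sym(n)$ moving $v$ points,
$$|\chi_\lambda(z)|/\chi_\lambda(1)\leq
\max(q,\lambda_1/n,\lambda'_1/n)^{cv}.$$

\begin{lemma}\label{high}
Let $CL\leq s\leq t/3$ and $t\leq n^{0.1}$. Suppose that $B(2\ell)$ is
wide, that there is a $t$-uniform word $\sigma$ of length $\ell$, and that
$|B(\ell)|\geq n^{t+4s}$. Then there is a $(t+s)$-uniform word of length
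$C\ell L^3t/s$.
\end{lemma}
\begin{proof}
Put $m=t+3s$ and $b=\lfloor s/(100L)\rfloor$. For an $m$-set $Z$, choose
$a$ uniformly in $B(\ell)$, and then $a'$ uniformly among the elements of
$B(\ell)$ agreeing with $a$ on $Z$. Let $F(Z)$ be the transition matrix of
$z_Z=aa'^{-1}$ on $\Omega^{(b)}$. We have $z_Z=1$ with probability at most
$n^m/|B(\ell)|\leq n^{-s}$.

Let $k\leq t+2s$, and call a $k$-set $W$ {\em bad} if
$\|F_\sigma(W)-F_*(W)\|>e^{-s/10}$. By Lemma~\ref{smooth}, the proportion
of bad sets is at most $e^{-s/5}$. If $W$ is not bad, then Roichman's bound
shows that $F_\sigma(W)$ has norm at most $e^{-cd}$ on the level $d$
functions on $(\Omega\setminus W)^{(b)}$, for $1\leq d\leq b$.

Let $g=\sigma_1a_1\cdots\sigma_Na_N$ with $N=\lceil CL\rceil$, where the
factors are independent copies of $\sigma$ and $a$. Follow a tuple $(Y,X)$
of $k+b$ distinct points along this product. If $W$ is the image of $Y$
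before step $i$, we reveal $\sigma_i$, a random $m$-set
$Z\supseteq W^{\sigma_i}$, and the restriction of $a_i$ to $Z$. We abandon
the trajectory if $W$ is bad.

Let $v$ be the conditional density of the image of $X$, relative to the
uniform law on $b$-tuples outside the image of $Y$. Each step transforms
$v$ by an average of bijections between the complements of the successive images of $Y$, so
it respects levels. If $v_d$ is the level $d$ part, its mean squared norm
after the step is $\langle v_d,F_\sigma(W)v_d\rangle$. Initially
$\|v_d\|^2\leq n^{2d}$. Counting abandoned trajectories as zero, we end with
$$\E\|v\|^2\leq1+\sum_{d\geq1}n^{2d}e^{-cdN}\leq1+1/n$$
for every $(Y,X)$.

Now let $Y$ have a sub-probability density $\phi$ with mean square norm
$\|\phi\|$, and let $X$ depend on $Y$ in any way. Since $g$ preserves the
uniform law, Jensen's inequality shows that the surviving image of $(Y,X)$
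has a density of squared norm at most $(1+1/n)\|\phi\|^2$. By
Cauchy--Schwarz, the abandoned mass is at most $N\|\phi\|e^{-s/10}$.

Put $r=\lfloor2s/b\rfloor$, and start at any tuple of length $t+rb$. Apply
$\sigma$, which makes the first $t$ entries nearly uniform. Then apply $r$
copies of $g$, adding $b$ entries to $Y$ each time. The transition matrix
of the whole product on $\Omega^{(t+rb)}$ is thereby split as $M_1+M_2$,
with nonnegative entries. Here $\|M_1\|\leq3$, and the row sums of $M_2$
are at most $3rNe^{-s/10}$. Its column sums are at most $1$, so
$\|M_2\|_\op\leq e^{-s/25}$.

An irreducible of level $d$, with $t<d\leq t+s$, occurs at least
$\binom{t+rb}{d}\geq2^{s/2}$ times. The norm of the product on it is thus
at most $e^{-s/25}+3\cdot2^{-s/4}\leq e^{-s/50}$. Lower levels are handled
by the initial $\sigma$. The product has length $O(\ell L^2)$, and
amplification finishes the proof.
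\end{proof}

\section{From uniform words to many elements}\label{markers}
\subsection{Counting conjugates}
An element $x$ is a {\em marker of type I} if $x^2\neq1$ and $x$ fixes at
least $\sqrt n/2$ points. It is a {\em marker of type $(R,j)$} if it has
prime order $R$ and fixes at least $j$ points.

\begin{lemma}\label{find}
If $R$ is prime and $B(\ell)$ is $(j+R)$-transitive, then $B(2n\ell)$
contains a marker of type I or $(R,j)$. If $B(\ell)$ is
$\lfloor L^3\rfloor$-transitive, then $B(n\ell)$ contains one of type I.
\end{lemma}
\begin{proof}
Choose $g\in B(\ell)$ with $j$ fixed points and an $R$-cycle. It has at
most $\sqrt{2n}$ distinct cycle lengths, so some $g^e$ with $1\leq e\leq n$
fixes at least $\sqrt n/2$ points. If $g^{2e}\neq1$, then $g^e$ has type I.
Otherwise $g$ has order at most $2n$, and a power has type $(R,j)$. For the
second claim, give $g$ a cycle of each prime length up to $2L$, so that its
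order exceeds $2n$.
\end{proof}

We use Mar\'oti's theorem~\cite{Maroti}. A primitive group of degree $s>24$
and order at least $s^{1+\log_2s}$ lies between $\Alt(m)^d$ and
$\Sym(m)\wr\Sym(d)$, acting on $d$-tuples of $k$-subsets of an $m$-set.

\begin{lemma}\label{count}
Let $100\leq M\leq n^{0.1}$. Suppose that $B(\ell)$ is $M$-transitive and
contains a marker $x$, and that $B(2\ell)$ is wide. Put
$K=|B(9\ell)|/(n)_M$.
\begin{enumerate}
\item If $x$ has type I, then $K\geq n^{M/7}$.
\item Let $x$ have type $(R,j)$, with $5\leq R\leq\sqrt L$,
$1000R\leq j\leq M\leq jL/1000$, and $20L/R\leq M\leq L^4$. Then either
$K>n^{j/(100R)}$, or there is a set $\Gamma$ with
$e^{\sqrt L/2}\leq|\Gamma|\leq n^{0.21}$ whose setwise stabilizer in
$B(n\ell)$ generates a group inducing at least $\Alt(\Gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{orbit}), at most $K$ elements of $B(4\ell)$ map one given
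$M$-tuple to another. Let $x$ fix $f$ points, and let
$\mathcal X=\{x^a\mid a\in B(\ell)\}$. If $f\geq M$, counting fixed tuples
gives $|\mathcal X|(f)_M\leq K(n)_M$.

In case 1 put $R=3$. In both cases, wideness puts more than half the points
in cycles of length at least $R$. So some $M$-tuple is made of
$\lceil M/R\rceil$ runs of at most $R$ consecutive points of cycles of $x$.
By transitivity every $M$-tuple has this form for some member of
$\mathcal X$, and each member accounts for at most $n^{\lceil M/R\rceil}$
tuples. Therefore
\begin{equation}\label{fixity}
(f)_M\leq Kn^{M/R+1}\qquad\mbox{if }f\geq M.
\end{equation}
This proves case 1.

In case 2 assume $K\leq n^{j/(100R)}$. Put $r=\lfloor M/R\rfloor$ and
$\rho=M-rR$. Count the pairs $(Y,Y^y)$, where $y\in\mathcal X$ and $Y$
lists $r$ nontrivial cycles of $y$ followed by $\rho$ other points. Each
$y$ gives at least $(n/2)^rn^\rho/2$ pairs, and at most $n^{M+\rho}$ pairs
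are possible. So $|\mathcal X|\leq2Kn^M/(n/2)^r$. By pigeonhole, the
centralizer $\mathcal C$ of $x$ in $B(2\ell)$ has at least $(n/2)^r/(4K)$
elements.

Let $Y$ be a tuple of $j'$ fixed points of $x$, with $j\leq j'\leq M$. An
element of $\mathcal C$ is determined up to $K$ choices by its action on
$Y$ and on $\lceil(M-j')/R\rceil$ points from distinct $R$-cycles. Hence
$$|Y^{\mathcal C}|\geq\frac{n^{j'/R-2}}{4K^22^{M/R}}\geq n^{0.97j'/R}.$$
Taking $j'=j$ gives $f\geq n^{0.97/R}$, which is much larger than $M$. Then
(\ref{fixity}) gives $f\leq n^{1.02/R}$. Let $Q$ be the group induced by
$\langle\mathcal C\rangle$ on the fixed points of $x$. Taking $j'=M$ shows
that {\em every} $M$-tuple of these points has a $Q$-orbit of size at
least $f^{0.9M}$.

So fewer than $M$ points lie in orbits smaller than $f^{0.9}$. Within a
larger orbit choose a minimal block $\Gamma$ of size $s\geq2$, possibly
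the whole orbit. A tuple made of pairs lying in common blocks has an orbit of size at
most $f^{M/2+1}s^{M/2}$. Thus $s\geq f^{0.7}$. The stabilizer of $\Gamma$
acts primitively on it, and has orbits of size at least $f^{0.9M-1}$ on
$\Gamma^{(M)}$. Since $M\geq10\log_2f$, Mar\'oti's theorem applies, and we
may take $k\leq m/2$.

Suppose $(k,d)\neq(1,1)$. Exchanging one point in one coordinate defines
an invariant connected graph of valency $dk(m-k)\leq2\sqrt s\log_2s$. A
tuple in which each point after the first is adjacent to an earlier one has an orbit of size
at most $s(2\sqrt s\log_2s)^M$, which is too small. So the stabilizer
induces at least $\Alt(\Gamma)$. It has Schreier generators of length at
most $2f+1$ in $\mathcal C$.
\end{proof}

\subsection{Proof of Theorem~\ref{tuples}}
We prove by induction on $n$ that there is a $k$-uniform word of length
$n^{C_0}$. No other constant below, including the lower bound on $n$,
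depends on $C_0$. Thus small $n$ are covered by taking $C_0$ large.

First let $S$ be an extremal generating set of $\Alt(n)$. We show that
either $\gamma(S)\geq n^{-C}$ or there is a $k$-uniform word of length
$n^{C+0.21C_0}$. We may assume that all balls used are wide: otherwise
Proposition~\ref{small} gives the uniform law on $G$ as such a word. Let
$M$ denote the level reached so far.

\begin{enumerate}
\item The Schreier graph on $\Omega^{(100)}$ is connected, so the lazy walk
gives a $100$-uniform word of length $n^C$. By Proposition~\ref{first} we
may assume $\log|B(n^C)|\geq L^{1.7}$. Lemma~\ref{low} now raises $M$ to
$\lceil L^{0.6}\rceil$, still with polynomial length.

\item Choose a prime $R$ between $\sqrt L/2$ and $\sqrt L$, put
$j=\lfloor M/2\rfloor$, and obtain a marker from Lemma~\ref{find}. We keep
this marker throughout the stage. Leave aside for now the second
alternative of Lemma~\ref{count}(2). That lemma gives
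$|B(9\ell)|\geq n^{M+cL^{0.1}}$, so Lemma~\ref{low} applies with
$\Delta=\lceil L^{0.05}\rceil$. Repeat until $M\geq C_1L$, for a large
constant $C_1$. The length is multiplied in total by
$C^{C_1L}L^{O(L^{0.95})}=n^{O(1)}$.

\item Obtain a new marker with $R=5$ and $j=\lfloor M/2\rfloor$.
Lemma~\ref{count} lets us apply Lemma~\ref{high} with
$s=\lfloor j/2500\rfloor$. Do this $\lceil\sqrt L\rceil$ times with the
same marker. This multiplies $M$ by at least $c\sqrt L$, and the length by
$n^{1+o(1)}$. Repeat with new markers, stopping as soon as $M\geq L^3$. At
most five markers are needed.

\item Obtain a marker of type I. Lemma~\ref{count}(1) lets us apply
Lemma~\ref{high} with $s=\lfloor M/30\rfloor$. Each application multiplies
the length by $L^{O(1)}$. After $O(L/\log L)$ applications we have
$M\geq k$, and the total factor is $n^{O(1)}$.
\end{enumerate}

Suppose the second alternative of Lemma~\ref{count}(2) occurs in stage 2
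or~3. Apply the inductive hypothesis to $\Gamma$. It gives more than
$\exp(L^5)$ elements in $B(\ell n^{1+0.21C_0})$. These suffice for all
remaining applications of Lemmas~\ref{low} and~\ref{high} in those two
stages. So this extra factor is paid at most once.

If there is a $k$-uniform word of length $\ell$, the triangle inequality
gives $\gamma(S)\geq1/(4n^3\ell^2)$. In all cases, then,
$\gamma(S)\geq n^{-C-0.42C_0}$. Any generating set of $\Alt(n)$ contains
one of size at most $n^2$. By extremality its symmetrization obeys the
same bound, and amplification gives a $k$-uniform word of length
$n^{C+0.42C_0}$. For $\Sym(n)$, first pass to Schreier generators of
$\Alt(n)$, of length at most $3$. For large $C_0$ the resulting exponent is
at most $C_0$. This completes the proof.

\section{Beyond the polynomial range}\label{beyond}
We now need growth at a constant cost in length.

\begin{proposition}\label{growth}
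There is a constant $\epsilon>0$ with the following property. Suppose
that $B(n^{12}\ell)$ is wide, that there is a $\lceil L^7\rceil$-uniform
word $\sigma$ of length $\ell$, and that $h=\log|B(\ell)|=n^\alpha$ with
$\alpha\geq1/\log L$. Then $\log|B(15\ell)|>(1+\epsilon\alpha)h$.
\end{proposition}

Put $\delta=\epsilon\alpha$ and $k=\lfloor(1-3\delta)h/L\rfloor$. For the
next two lemmas we assume the hypotheses, and that
$\log|B(15\ell)|\leq(1+\delta)h$. Implied constants do not depend on
$\epsilon$. By wideness, an element of $B(\ell)$ is determined by its
action on any $\lceil0.37n\rceil$ points. In particular $h/L\leq0.37n+1$.

\subsection{Stabilizers are small}
\begin{lemma}\label{profile}
At least half of all $k$-sets $Y$ satisfy
$\log|B(14\ell)_{(Y)}|=O(\delta h)$.
\end{lemma}
\begin{proof}
Let $a$ be uniform in $B(\ell)$, and let $y_1,y_2,\ldots$ be a random
ordering of $\Omega$. Let $u_jL$ be the entropy of $y_{j+1}^a$ given the
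ordering and $y_1^a,\ldots,y_j^a$. Then $1\geq u_0\geq u_1\geq\cdots$ and
$L\sum u_j=h$. Define $u'_j$ in the same way for $g=a\sigma a'$, where $a'$
is an independent copy of $a$. We claim that for $j\geq1$ and
$m=\lceil(1+\delta)j\rceil\leq n/2$,
\begin{equation}\label{sharpen}
u'_j\geq(1-O(\delta))(2u_m-u_m^2)-O(L^{-4}).
\end{equation}

Reveal the ordering, the images $y_1^a,\ldots,y_j^a$ (forming a set $W$),
the element $\sigma$, a random $m$-set $Z\supseteq W^\sigma$, and the
restriction of $a'$ to $Z$. This can only lower the entropy of
$x_2=y_{j+1}^g$. Let $p$ be the conditional law of $x_1=y_{j+1}^a$, and let
$P$ be the conditional transition matrix of $a'$ on $\Omega$. Put
$\iota_1=-\log p(x_1)$ and $\iota_2=-\log P(x_1^\sigma,x_2)$. Then
$$u'_jL\geq\E\big[-\log(e^{-\iota_1-\iota_2}+\Theta)\big],\qquad
\Theta=\sum_{x\neq x_1}p(x)P(x^\sigma,x_2),$$
and the quantity in brackets is nonnegative.

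Apply Lemma~\ref{smooth} to $F(Z)=\E\,PP^T$. The set $W$ is uniform, and
the off-diagonal entries of $F_*(W)$ are at most $2/n$. Hence
$\E\Theta\leq3/n$, and $\Theta\leq L^4/n$ with probability $1-O(L^{-4})$.

Put $L'=L+10\log L$ and $v_i=\min(\iota_i/L',1)$. When $\Theta\leq L^4/n$,
the bracket is at least
$$(1-\delta)L'\big(1-(1-v_1)(1-v_2)\big)-n^{-1/3}.$$
A random variable with at most $n$ values has surprisal above $L+r$ with probability
at most $e^{-r}$. So $\E v_1\geq(1-\delta)u_j-L^{-10}$. Next apply
Lemma~\ref{smooth} to the function on $\Omega$ whose value at $x$ is the
mean of $v_2$ given $Z$ and $x_1^\sigma=x$. Given $a$ and the ordering, the
mean of $v_2$ is then a constant, up to an average error of $n^{-50}$.
This constant is at least $(1-O(\delta))u_m-L^{-10}$; the loss accounts for
the chance that $x_1^\sigma\in Z$. Since $u_j\geq u_m$, this proves
(\ref{sharpen}).

If the first $j$ images leave at least two choices for $a$, then two
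independent choices differ with probability at least $1/2$, and so differ at
$y_{j+1}$ with probability at least $0.3$. Thus $a$ is undetermined with
probability at most $u_jL/0.3$. It follows that the indices with
$u_jL<\delta$ contribute at most $4\delta h$ to $L\sum u_j$. There are at
most $h/\delta$ other indices. Sum (\ref{sharpen}) over the $j$ for which
$m$ is one of these. By monotonicity, replacing $m$ by $j$ costs a factor
$1+\delta$ and a bounded number of terms. Since
$L\sum u'_j\leq(1+\delta)h$, we obtain
$$L\sum_ju_j(1-u_j)=O(\delta h).$$

Let $m_0$ be the number of indices with $u_j\geq1/2$. Then
$m_0L\leq(1+O(\delta))h$ and $L\sum_{j\geq m_0}u_j=O(\delta h)$. Hence also
$L\sum_{j\geq k}u_j=O(\delta h)$. By Markov's inequality, half of all
$k$-tuples have at least $e^{h-O(\delta h)}$ images under $B(\ell)$. Now
apply (\ref{orbit}).
\end{proof}

\subsection{Two elements with long orbits}
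\begin{lemma}\label{pair}
For all but $o(1)$ of the $k$-sets $Y$, there are
$q_1,q_2\in B(10\ell)_{(Y)}$ such that at most $L^{12}$ orbits of
$\langle q_1,q_2\rangle$ cover at least $0.6n$ points.
\end{lemma}
\begin{proof}
Put $b=\lceil L^4\rceil$. By pigeonhole, every set $Z$ of size
$\lfloor(1-\delta)h/L\rfloor$ is fixed pointwise by some $z_Z\neq1$ in
$B(2\ell)$. Apply Lemma~\ref{smooth} with
$|W|=\lfloor(1-2\delta)h/L\rfloor$. For all but $n^{-b}$ of the sets $W$,
we obtain a random element of $B(4\ell)_{(W)}$ whose transition
probabilities on $\Omega^{(b)}$ are within $n^{-10b}$ of those of a uniform
conjugate of $z_Z$.

Let $R$ be a prime in $(10L,20L]$, and choose distinct points
$\alpha_i,\beta_i$ outside $W$, indexed modulo $R$. A uniform conjugate maps every
$\alpha_i$ to $\beta_i$ with probability at least $n^{-2R}$. The same holds
for mapping every $\beta_i$ to $\alpha_{i+1}$. So some
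$q_W\in B(8\ell)_{(W)}$ has an $R$-cycle. Call a cycle {\em long} if its
length exceeds $r=\lfloor10L\rfloor$. The power of $q_W$ with exponent
${\rm lcm}(1,\ldots,r)\leq n^{11}$ is nontrivial. By wideness, more than
$0.63n$ points lie in long cycles of $q_W$. For exceptional $W$ put
$q_W=1$.

Apply Lemma~\ref{smooth} again, passing from the sets $W$ to the $k$-sets.
For all but $o(1)$ of the sets $Y$, we get a random $q\in B(10\ell)_{(Y)}$
that imitates a uniform conjugate of $q_W$ to the same precision. Let
$q_1,q_2$ be independent copies.

Start at a random point $\alpha\notin Y$. If it is in a long cycle of
$q_1$, walk for $\lceil\log_2n\rceil$ steps, using $q_1$ and $q_2$
alternately, as follows. Among the next $r$ points of the current cycle,
find those lying in long cycles of the other permutation, and move to a
random one. If there are fewer than two, end the walk at $\alpha$. Run two
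independent such walks from $\alpha$. This evaluates each $q_i$ at fewer
than $b$ points. So, up to a negligible error, we may calculate with
uniform conjugates of nonexceptional $q_W$.

Expose these conjugates as they are evaluated. With probability
$1-O(b^2r/n)$, the cycle segments explored have no accidental overlaps.
Each step has at least two options with probability at least $1-n^{-2}$.
When both events hold, the walks end at the same point only if they make
the same choices throughout, which has probability at most $1/n$. Thus the
probability that the walks start and have the same endpoint is $O(L^9/n)$.

On the other hand, given $q_1,q_2,\alpha$, the endpoints are independent
and lie in the orbit of $\alpha$. They agree with probability at least the
reciprocal of its size. So the expected number of points in long cycles of
$q_1$ but in orbits smaller than $n/L^{12}$ is $o(n)$. The expected number
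in long cycles of $q_1$ exceeds $0.62n$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{growth}]
Choose $Y$ satisfying both lemmas, and let $N$ be its setwise stabilizer in
$B(2\ell)$. By pigeonhole, $|N|\geq e^h/\binom nk\geq k!$, so
$\log|N|\geq\alpha h/3$.

An element $x\in N$ is determined by $q_1^x$, $q_2^x$, and the image of one
point from each of the orbits in Lemma~\ref{pair}. Indeed, the quotient of two elements
with the same data centralizes $q_1$ and $q_2$ and fixes $0.6n$ points,
so it is trivial by wideness. Both $q_i^x$ lie in $B(14\ell)_{(Y)}$. Hence
$\log|N|\leq O(\epsilon\alpha h)+L^{13}$. This is a contradiction if
$\epsilon$ is small.
\end{proof}

\subsection{The diameter bound}\label{conclusion}
Suppose first that $\alpha\geq1/\log L$ and $|B(\ell)|\geq\exp(n^\alpha)$.
Multiply $\ell$ by $n^{C_0}$, so that the proof of Theorem~\ref{tuples}
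supplies the uniform word in Proposition~\ref{growth}. Each application of
that proposition multiplies $\ell$ by $15$, and multiplies the exponent
$\log h/L$ by at least $1+c/L$. This exponent stays below $2$. So wideness
must fail within $O(L\log(2/\alpha))$ applications, and
Proposition~\ref{small} bounds the diameter by
$\ell n^{O(\log(2/\alpha))}$.

By Theorem~\ref{tuples}, this applies to every generating set with
$\ell=n^{C_0}$ and $\alpha=1/\log\log n$. That proves Theorem~\ref{main},
which in turn gives Theorem~\ref{large} for the remaining values of
$\alpha$.

All of the superpolynomial cost is incurred while $\log|B(\ell)|$ lies
between $n^{1/\log\log n}$ and a fixed power of $n$. In this range,
Lemmas~\ref{high} and~\ref{count} increase $\log|B(\ell)|$ by a constant
factor, but multiply the length by a power of $\log n$.
Proposition~\ref{growth} multiplies the length by a constant, but gains
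only the factor $1+\epsilon\alpha$. A constant gain at a constant cost would
prove Babai's conjecture for the alternating groups.

\end{document}
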